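\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\caT}{\mathcal T}
\newcommand{\caA}{\mathcal A}
\newcommand{\caH}{\mathcal H}
\newcommand{\caL}{\mathcal L}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\HH}{\mathbb H}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\eq}{\operatorname{eq}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\artanh}{\operatorname{artanh}}
\newcommand{\arsinh}{\operatorname{arsinh}}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\begin{document}

\title{The Weil-Petersson metric and the complex Monge-Amp\`ere equation\footnote{2020 Mathematics Subject Classification Primary: 32G15; Secondary: 32W20, 30F60, 14H15.}}
\author{Claude}
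\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The geodesic equation for K\"ahler metrics on Teichm\"uller space is solved, starting at the Weil-Petersson metric, with initial velocity the length of a measured lamination or the energy of harmonic maps. In the first case the solution is given by grafting and exists for all time. In the second it exists on shrinking Teichm\"uller balls. The solutions are used to characterize length and energy by extremal problems for plurisubharmonic functions. Applications are a sharp lower bound for volumes of subvarieties and a formula for the extremal growth of modular forms vanishing along the Deligne-Mumford boundary.
\end{abstract}

\section{Introduction}

Let $\caT$ be the Teichm\"uller space of closed surfaces of genus $g\ge2$ and let $\omega$ be the Weil-Petersson (WP) K\"ahler form. Geodesic-lengths and $\omega$ have elementary descriptions in Fenchel-Nielsen coordinates, while the complex structure has none. Twist-length duality and the convexity of length relate these structures infinitesimally \cite{WFN,WNi}. The normal form of \cite{Wext} relates them asymptotically, as lengths tend to zero. We establish a relation that is exact and holds on all of $\caT$.

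A path of K\"ahler forms $\omega_y=\omega+dd^c\Phi(\cdot,y)$ is a geodesic in the sense of Mabuchi, Semmes and Donaldson if
\begin{equation}\label{geod}
\Phi_{yy}=\|\grad\Phi_y\|^2_{\omega_y},
\end{equation}
where subscripts on $\Phi$ denote derivatives. This is a form of the homogeneous complex Monge-Amp\`ere equation. Its Cauchy problem is ill posed, and analytic data in general give only a local solution. In Theorem \ref{main} we show that for each measured lamination $\lambda$ the grafted forms $(\gr_{y\lambda})_*\omega$, $y\ge0$, are K\"ahler and make up a geodesic ray. The initial velocity is $\ell_\lambda/2$, and the potential is asymptotic to $y^2\Ext_\lambda/4$. The ray thus leads from hyperbolic length to extremal length. The same theorem treats the energy $E_R$ of harmonic maps from a fixed surface $R$. That solution is defined at time $y$ on the Teichm\"uller ball of radius $\artanh e^{-y}$ about $R$, and its velocity blows up at the boundary.

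Length and energy can consequently be recovered from K\"ahler potentials. Consider the largest non positive $\omega$-plurisubharmonic function with singularity $-r^2/\Ext_\lambda$. We compute it in Theorem \ref{env} and find that it is negative exactly where $\ell_\lambda<2r$. The largest such function with a logarithmic pole at $R$ is negative exactly on a sublevel set of $E_R$. A sharp bound for the WP volume of subvarieties through $R$ follows in Corollary \ref{vol}.

On the Deligne-Mumford compactification the extremal problem concerns modular forms. Take the forms of arbitrary weight $k$ and WP norm at most one that vanish to order $k\tau$ along the boundary. In Theorem \ref{modular} we bound them pointwise in terms of grafting, for every $\tau$. When $2\pi\sqrt\tau$ is less than the collar constant $2\arsinh1$ the bound is their exact extremal function, and it vanishes precisely on the surfaces of systole at least $2\pi\sqrt\tau$. In this range the thick-thin decomposition of moduli space is the free boundary of a problem about holomorphic sections.

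The general correspondence between (\ref{geod}) and Hamiltonian flows in imaginary time is due to Semmes \cite{Sem} and Donaldson \cite{Don}. See \cite{MN} for short time analytic solutions and \cite{RZ} for obstructions. Lemma \ref{cont} is a version of this correspondence. The passage to extremal functions by Legendre transform follows Ross and Witt Nystr\"om \cite{RW1,RW2}. Our contribution is to solve these problems globally for the WP metric. For grafting we rely on McMullen's complex earthquakes \cite{McM} and on the theorem of Scannell and Wolf \cite{SW}. The closest earlier result is the theorem of Krasnov and Schlenker \cite{KS} that projective grafting is symplectic. The discs used for the energy are the complex landslides of Bonsante, Mondello and Schlenker \cite{BMS1,BMS2}, and their boundary circles are orbits of Hitchin's circle action \cite{Hit}. The saddle point argument of Section \ref{balls} is in the spirit of Gerstenhaber and Rauch \cite{GR}; Martin and Yao \cite{MY} use a different saddle point to pass from harmonic to Teichm\"uller maps. Grafting along systoles below the collar constant appears in the string vertices of Costello and Zwiebach \cite{CZ}. Bakker and Grushevsky \cite{BG} study large orders of vanishing along the boundary in large genus.

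Section \ref{basics} collects what is needed about grafting and harmonic maps, and Section \ref{balls} provides the analog for energy of the Scannell-Wolf theorem. The geodesics are constructed in Section \ref{geodesics}. The extremal problems are solved on $\caT$ in Section \ref{extremal} and on the compactified moduli space in Section \ref{systole}.

\section{Earthquakes, grafting and harmonic maps}\label{basics}

We recall two Hamiltonian flows on $\caT$ whose orbits extend holomorphically to the upper half plane $\HH$. The WP pairing of harmonic Beltrami differentials is $\langle\mu,\mu'\rangle=\Re\int\mu\overline{\mu'}\,dA$, and $\omega(U,V)=\langle JU,V\rangle$. Put $d^cf=-df\circ J$, so that $dd^c=2i\partial\overline\partial$. A function is \emph{$\omega$-psh} if its sum with a local potential for $\omega$ is plurisubharmonic. Write $d_T$ for the Teichm\"uller distance and $A=4\pi(g-1)$ for the hyperbolic area.

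For a weighted multicurve $\lambda=\sum a_j\alpha_j$, the conformal structure $\gr_\lambda X$ is obtained by inserting a flat cylinder of height $a_j$ along each geodesic $\alpha_j$ of $X$. Grafting and the right earthquake $\eq_\lambda$ extend continuously to measured laminations.

\begin{theorem}\label{graft}
Let $\lambda_1,\dots,\lambda_m$ be a single nonzero measured lamination or a collection of disjoint simple closed geodesics. For $z=x+iy\in\overline{\HH}{}^m$ put
\[
F(X,z)=\gr_{\sum y_j\lambda_j}\bigl(\eq_{\sum x_j\lambda_j}X\bigr).
\]
Then $F$ is real analytic and is holomorphic in $z$. The earthquake flows commute, preserve the lengths $\ell_{\lambda_j}$, and are generated by the fields $\frac12J\grad\ell_{\lambda_j}$. Each map $\gr_\lambda$ is a real analytic diffeomorphism of $\caT$.
\end{theorem}

The first statement is from \cite[Sec.~2]{McM}. Joint analyticity can be seen in shear-bend coordinates \cite{Bon}: the holonomy of the grafted projective structure is obtained by adding $\sum z_j\lambda_j$ to the shearing cocycle of $X$, and holonomy gives local holomorphic coordinates for projective structures. The second statement is from \cite{WFN,Ker} and the third is \cite[Thm.~A]{SW}.

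For $Y=\gr_\lambda X$ there are Tanigawa's inequalities \cite{Tan}
\begin{equation}\label{tan}
\frac{\ell_\lambda(X)^2}{\ell_\lambda(X)+A}\ \le\ \Ext_\lambda(Y)\ \le\ \ell_\lambda(X).
\end{equation}
For a multicurve the lower bound comes from the grafted metric and the upper bound from the inserted cylinders. The general case follows by continuity. The grafted metric dominates the hyperbolic metric of $Y$ \cite{Tan,McM}, so each component of a multicurve satisfies the first of the inequalities
\begin{equation}\label{comp}
\ell_{\alpha_j}(Y)\le\ell_{\alpha_j}(X),\qquad \Ext_{\sum a_j\alpha_j}\ge\sum a_j^2\Ext_{\alpha_j}.
\end{equation}
The second holds because the left side is $\sum a_j^2/M_j$, for $M_j$ the moduli of the Jenkins-Strebel annuli.

Now fix $R\in\caT$ with hyperbolic metric $\sigma|dw|^2$. For a holomorphic quadratic differential $\varphi\in Q(R)$ there is a unique positive solution $\caH$ of
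\begin{equation}\label{boch}
\Delta\log\caH=2\caH-2\caL-2,\qquad \caL=|\varphi|^2/(\sigma^2\caH).
\end{equation}
It depends real analytically on $\varphi$, since the linearized equation is invertible. The Beltrami differential $\nu_\varphi=\overline\varphi/(\sigma\caH)$ satisfies $|\nu_\varphi|^2=\caL/\caH<1$. The metric $\sigma\caH|dw+\nu_\varphi d\overline w|^2$ is hyperbolic, and the identity map from $R$ to it is harmonic with Hopf differential $\varphi$. Wolf \cite{Wf} showed that $\varphi\mapsto[\nu_\varphi]$ is a diffeomorphism from $Q(R)$ to $\caT$, and that the energy $E_R=\int_R(\caH+\caL)\,dA$ is proper. Since $\int_R(\caH-\caL)\,dA=A$, we can define
\begin{equation}\label{disc}
h_R=\tfrac14(E_R-A)=\tfrac12\int_R\caL\,dA,\qquad F(X,z)=[e^{iz}\nu_\varphi]\quad\mbox{for }X=[\nu_\varphi].
\end{equation}
This $F$ is real analytic and is holomorphic in $z\in\HH$. For real $z=x$ it is the circle action $\varphi\mapsto e^{-ix}\varphi$, which preserves $h_R$ and is free away from $R$. The action is known to be Hamiltonian \cite{Hit,BMS2}. We include the calculation to fix the constant.

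\begin{lemma}\label{ham}
The circle action is generated by $J\grad h_R$.
\end{lemma}
\begin{proof}
Let $f:R\to X$ be the harmonic map, $\nu$ its Beltrami differential and $\rho|d\eta|^2$ the hyperbolic metric of $X$. A harmonic Beltrami differential $\mu$ on $X$ varies the metric by $\rho(\overline\mu\,d\eta^2+\mu\,d\overline\eta^2)$. The map $f$ is critical for the energy, so it may be held fixed in computing the variation. After a change of variables,
\[
dE_R(\mu)=4\,\Re\int_X\overline\mu\,\beta\,dA,\qquad
\beta\circ f=\frac{f_wf_{\overline w}}{|f_w|^2-|f_{\overline w}|^2}=\frac{\nu}{1-|\nu|^2}\,\frac{f_w}{\overline{f_w}}.
\]
Hence $\grad h_R=[\beta]$. By the composition formula for Beltrami differentials, $[\beta]$ is also the derivative of $\zeta\mapsto[\zeta\nu]$ at $\zeta=1$.
\end{proof}

\section{Harmonic maps and Teichm\"uller balls}\label{balls}

We need to invert the maps $F(\cdot,iy)$ of (\ref{disc}). The method is to realize each preimage as the saddle point of an action.

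Fix $0<s<1$ and $Y\in\caT$ with hyperbolic metric $ds_Y^2$. Let $f:R\to Y$ be a diffeomorphism compatible with the markings, with Beltrami differential $\mu_f$, and let $m_f$ be the function $|\mu_f|^2/(1-|\mu_f|^2)$ transported to $Y$. For a smooth function $\psi$ on $Y$ put
\[
\caA(f,\psi)=(s^{-2}-1)\int_Ym_fe^{2\psi}\,dA-\int_Y\bigl(|\nabla\psi|^2+e^{2\psi}-1-2\psi\bigr)\,dA.
\]
The first integral is half the difference between the energy of $f$ and the area, both for the target metric $e^{2\psi}ds_Y^2$. If $K$ is the curvature of that metric, the critical points of $\caA$ are given by
\begin{equation}\label{EL}
f\mbox{ is harmonic for }e^{2\psi}ds_Y^2,\qquad K+1=(s^{-2}-1)m_f.
\end{equation}
Suppose $|\mu_f|<s$, which is equivalent to $(s^{-2}-1)m_f<1$. Then $\caA(f,\cdot)$ is strictly concave, with negative definite Hessian. At a critical point we also have $K<0$. A harmonic diffeomorphism to a negatively curved target is the unique minimizer of energy in its class and has positive definite second variation \cite{Har}. A critical point with $|\mu_f|<s$ therefore satisfies
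\begin{equation}\label{saddle}
\caA(f,\psi')\le\caA(f,\psi)\le\caA(f',\psi),
\end{equation}
with equalities only for $\psi'=\psi$ and $f'=f$.

\begin{lemma}\label{ball}
The map $\varphi\mapsto[s\nu_\varphi]$ is a diffeomorphism from $Q(R)$ onto the open Teichm\"uller ball of radius $\artanh s$ about $R$.
\end{lemma}
\begin{proof}
Given $\varphi$, write $\nu=\nu_\varphi$ and $Y=[s\nu]$. The metric $G=\sigma\caH|dw+s\nu\,d\overline w|^2$ equals $f^*(e^{2\psi}ds_Y^2)$ for a pair $(f,\psi)$ with $\mu_f=s\nu$. The Hopf differential of $f$ is $s\varphi$, so $f$ is harmonic. Its holomorphic and antiholomorphic energy densities are $\caH$ and $s^2\caL$. The Bochner formula reads $\Delta\log\caH=-2K(\caH-s^2\caL)-2$. Comparison with (\ref{boch}) gives
\[
K=-\frac{1-|\nu|^2}{1-s^2|\nu|^2},
\]
which is the second equation of (\ref{EL}). So $(f,\psi)$ is a critical point with $|\mu_f|<s$.

If $\varphi_1,\varphi_2$ have the same image $Y$, then (\ref{saddle}) gives
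\[
\caA(f_1,\psi_1)\ge\caA(f_1,\psi_2)\ge\caA(f_2,\psi_2)\ge\caA(f_2,\psi_1)\ge\caA(f_1,\psi_1).
\]
The two pairs coincide, and so do their Hopf differentials. The map is injective.

Let $\dot\varphi$ be in the kernel of the differential and let $G_t$ be the metric for $\varphi+t\dot\varphi$. The variation of conformal structure is infinitesimally trivial. Hence there are smooth families $f_t,\psi_t$, for the fixed surface $Y$, with $f_t^*(e^{2\psi_t}ds_Y^2)=G_t+O(t^2)$ in $C^\infty$. They satisfy (\ref{EL}) up to $O(t^2)$, so $(\dot f,\dot\psi)$ is a null vector of the Hessian of $\caA$. On pairing with $(\dot f,-\dot\psi)$ the mixed terms cancel, leaving
\[
\caA_{ff}(\dot f,\dot f)-\caA_{\psi\psi}(\dot\psi,\dot\psi)=0.
\]
Thus $\dot f$ and $\dot\psi$ vanish, and with them $\dot G$ and $\dot\varphi$. The map is a local diffeomorphism.

The image lies in the stated ball because $\sup|\nu|<1$. It remains to show that the map is proper into the ball. Let $\varphi_n=t_nq_n$ with $t_n\to\infty$ and $q_n\to q\ne0$. Since $\caH\ge|\varphi|/\sigma$, we have
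\[
t_n\int_R|q_n|(1-|\nu_{\varphi_n}|^2)\le\int_R(\caH-\caL)\,dA=A.
\]
Along a subsequence $s\nu_{\varphi_n}\to s\overline q/|q|$ almost everywhere, and the corresponding points of $\caT$ converge. By Teichm\"uller's theorem the limit is at distance $\artanh s$ from $R$.
\end{proof}

\section{Continuation of the WP form}\label{geodesics}

We treat the two flows together. Let $h_1,\dots,h_m$ be smooth functions on $\caT$. Suppose the fields $J\grad h_j$ generate an action $\theta$ of $\mathbb R^m$ that preserves each $h_j$. A \emph{continuation} of $\theta$ is a smooth map $F:\caT\times\overline{\HH}{}^m\to\caT$, holomorphic in the second variable, with the following properties.
\begin{enumerate}
\item For real $x$, $F(X,x)=\theta_xX$ and $F(\theta_xX,z)=F(X,z+x)$.
\item Each $F_y=F(\cdot,iy)$ is a diffeomorphism onto an open set $D_y$, and $D_y\subset D_{ty}$ for $0\le t\le1$.
\end{enumerate}
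Theorem \ref{graft} gives a continuation with $h_j=\ell_{\lambda_j}/2$ and $D_y=\caT$. Lemmas \ref{ham} and \ref{ball} give one with $h=h_R$ and $D_y$ the ball of radius $\artanh e^{-y}$. On $D_y$ define
\begin{equation}\label{pot}
\omega_y=(F_y)_*\omega,\qquad h_{j,y}=h_j\circ F_y^{-1},\qquad\Phi(Y,y)=\int_0^1\sum_jy_j\,h_{j,ty}(Y)\,dt.
\end{equation}
We also view $\Phi$ as a function of $(Y,z)$ that is independent of $\Re z$. The graphs $\{(F(X,z),z)\}$ are called the \emph{leaves}.

\begin{lemma}\label{cont}
For a continuation the forms $\omega_y$ are K\"ahler and $\omega_y=\omega+dd^c\Phi(\cdot,y)$. With gradients and pairing taken for $\omega_y$,
\begin{equation}\label{hess}
\Phi_{y_j}=h_{j,y},\qquad\Phi_{y_jy_k}=\langle\grad h_{j,y},\grad h_{k,y}\rangle.
\end{equation}
In the variables $(Y,z)$ the form $\Omega=\omega+dd^c\Phi$ is semipositive, and its kernel is the tangent space of the leaves.
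\end{lemma}
\begin{proof}
Let $p,p'$ be two of the holomorphic coordinates of a Bers embedding, and fix $X$ and $y$. The Poisson bracket
\[
B(\zeta)=\{p\circ F(\cdot,\zeta y),\ p'\circ F(\cdot,\zeta y)\}(X)
\]
is holomorphic for $\zeta\in\HH$ and continuous on the closure. For real $\zeta$ the map $F(\cdot,\zeta y)$ preserves $\omega$, and holomorphic functions Poisson commute on a K\"ahler manifold. So $B$ vanishes on $\mathbb R$, and hence identically. At $\zeta=i$ this says that holomorphic functions Poisson commute for $\omega_y$, that is, $\omega_y$ has type $(1,1)$. The forms $\omega_{ty}$ are nondegenerate, so their signature at $F_{ty}X$ does not depend on $t$. Therefore $\omega_y$ is K\"ahler.

Push forward preserves Hamiltonian fields. By property 1 and holomorphy, at the point $F(X,z)$ we have
\[
\partial_{x_j}F=\xi_j:=J\grad h_{j,y},\qquad\partial_{y_j}F=J\xi_j=-\grad h_{j,y}.
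\]
Differentiating $h_{k,y}\circ F_y=h_k$ gives $\partial_{y_j}h_{k,y}=\langle\grad h_{j,y},\grad h_{k,y}\rangle$. This is symmetric in $j$ and $k$, so $\sum h_{j,y}\,dy_j$ is closed in $y$, and (\ref{hess}) follows. Contraction of $\omega_y$ with $J\xi_j$ gives $-d^ch_{j,y}$. Differentiating $F_y^*\omega_y=\omega$ therefore gives $\partial_{y_j}\omega_y=dd^ch_{j,y}$, and so $\omega_y=\omega+dd^c\Phi(\cdot,y)$.

With $d$ and $d^c$ on the right acting in the variable $Y$,
\[
\Omega=\omega_y+\sum_j\bigl(dx_j\wedge dh_{j,y}+dy_j\wedge d^ch_{j,y}\bigr)+\sum_{j,k}\Phi_{y_jy_k}\,dx_j\wedge dy_k.
\]
We have $dh_{j,y}(\xi_k)=0$ and $d^ch_{j,y}(\xi_k)=\Phi_{y_jy_k}$, and the contraction of $\omega_y$ with $\xi_k$ is $-dh_{k,y}$. It follows that $\partial_{x_k}+\xi_k$ is in the kernel of $\Omega$. The kernel of a $(1,1)$-form is $J$-invariant, so it contains the tangent space of the leaf. On the complementary subspace $dz=0$ the form is $\omega_y$, which is positive.
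\end{proof}

For $m=1$ we drop the index $j$. Then (\ref{hess}) is the geodesic equation (\ref{geod}), with $\Phi=0$ and $\Phi_y=h$ at $y=0$.

\begin{theorem}\label{main}
(a) For a nonzero measured lamination $\lambda$ the forms $(\gr_{y\lambda})_*\omega$, $y\ge0$, are K\"ahler. They are a geodesic ray from the WP metric, with potential
\[
\Phi(Y,y)=\frac12\int_0^y\ell_\lambda(\gr_{t\lambda}^{-1}Y)\,dt.
\]
The null leaves are the graphs of the complex earthquakes along $\lambda$, and
\begin{equation}\label{asym}
0\le\Phi-\tfrac14y^2\Ext_\lambda\le\tfrac12y\,(A\Ext_\lambda)^{1/2}.
\end{equation}
(b) For $R\in\caT$ the geodesic from the WP metric with initial velocity $h_R$ exists at time $y$ on the Teichm\"uller ball of radius $\artanh e^{-y}$ about $R$. The null leaves are the graphs of the maps (\ref{disc}). With $s=e^{-y}$,
\begin{equation}\label{minmax}
\Phi=\tfrac14\sup_\psi\inf_f\caA(f,\psi),\qquad 0\le\Phi\le\tfrac12h_y.
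\end{equation}
In both cases $h_y(Y)$ increases strictly to infinity on the interval of existence, except for $Y=R$ in (b).
\end{theorem}
\begin{proof}
The statements on geodesics and leaves are Lemma \ref{cont}. The function $\ell_\lambda$ has no critical point and $h_R$ has only $R$, so strict monotonicity follows from (\ref{hess}).

For (a) apply (\ref{tan}) to $y\lambda$ and $X=\gr_{y\lambda}^{-1}Y$. Solving for $\ell_\lambda(X)=2h_y(Y)$ gives
\[
y\Ext_\lambda\le2h_y\le y\Ext_\lambda+(A\Ext_\lambda)^{1/2}.
\]
So $h_y\to\infty$, and integration gives (\ref{asym}).

For (b), by (\ref{saddle}) the sup-inf is the value of $\caA$ at the critical point of Lemma \ref{ball}. There $\int_Ym_fe^{2\psi}dA=s^2\int_R\caL\,dA=2s^2h_y$. In differentiating a critical value with respect to $y$ only the coefficient $e^{2y}-1$ contributes, so the derivative is $4h_y$. The value tends to $0$ with $y$, and hence equals $4\Phi$. The second integral in $\caA$ is non negative, so $4\Phi\le2(1-s^2)h_y$. Finally let $Y\ne R$ and let $y$ increase to $y_*=-\log\tanh d_T(R,Y)$. If $h_y(Y)$ were bounded, then $F_y^{-1}Y$ would stay in a compact set. A limit point would give $Y\in D_{y_*}$, which is false.
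\end{proof}

Given $r>0$ and $Y$ with $h(Y)<r$, other than $Y=R$ in (b), there is thus exactly one $y>0$ with $h_y(Y)=r$, and it depends smoothly on $Y$. The curves $F(X,\cdot)$ with $h(X)=r$ therefore foliate the set of these $Y$. In particular every complex earthquake is injective on $\HH$.

\section{Extremal WP potentials}\label{extremal}

We now take the Legendre transform in time. For $r>0$ and either case of Theorem \ref{main} put
\[
u_r(Y)=\inf_y\,\bigl(\Phi(Y,y)-ry\bigr),
\]
the infimum taken over the interval of existence. We write $u_{\lambda,r}$ in case (a) and $u_{R,r}$ in case (b). The function $\Phi$ is convex in $y$ with derivative $h_y$. So $u_r=0$ where $h\ge r$. Where $h<r$ we have $u_r<0$, and except at $R$ the infimum is attained when $h_y(Y)=r$. Consequently
\begin{equation}\label{onleaf}
u_r(F(X,z))=\Phi(F(X,z),y)-ry\qquad\mbox{if }h(X)=r.
\end{equation}

We use Kiselman's minimum principle \cite{Kis}. It states that if a plurisubharmonic function on the product of a ball and a convex tube domain is invariant under the translations of the tube, then its infimum over the tube is plurisubharmonic.

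\begin{theorem}\label{env}
(a) The function $u_{\lambda,r}$ is the largest $\omega$-psh function $v\le0$ on $\caT$ with
\begin{equation}\label{growth}
\limsup_{\Ext_\lambda\to0}\ \Ext_\lambda\cdot v\le-r^2.
\end{equation}
It is negative exactly on $\{\ell_\lambda<2r\}$, and
\begin{equation}\label{ubd}
0\le u_{\lambda,r}+r^2/\Ext_\lambda\le r\,(A/\Ext_\lambda)^{1/2}.
\end{equation}
(b) The function $u_{R,r}$ is the largest $\omega$-psh function $v\le0$ on $\caT$ with $v\le r\log d_T(R,\cdot)+O(1)$ near $R$. It is negative exactly on $\{E_R<A+4r\}$, and $u_{R,r}=r\log d_T(R,\cdot)+O(1)$ near $R$.
\end{theorem}
\begin{proof}
Consider a point, different from $R$ in case (b). It has a coordinate ball on which $h_{y_1}>r$ for some $y_1$. On this ball the infimum can be taken over $0<y<y_1$, so $u_r$ is continuous. By Lemma \ref{cont} and the minimum principle $u_r$ is $\omega$-psh there.

In case (a) the bounds (\ref{ubd}) follow from (\ref{asym}). For the lower bound minimize $\frac14y^2\Ext_\lambda-ry$, and for the upper bound take $y=2r/\Ext_\lambda$.

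In case (b) write a point $Y\ne R$ of $\{h_R<r\}$ as $[e^{-y}\nu_\varphi]$, with $\varphi$ in the compact set where $h_R=r$. The tangent vector defined by $\nu_\varphi$ at $R$ is nonzero, since $\int\nu_\varphi\varphi>0$. Also $[\zeta\nu_\varphi]\ne R$ for $0<|\zeta|\le1$, by Lemma \ref{ball} and Wolf's theorem. By compactness $\log d_T(R,Y)=-y+O(1)$. By (\ref{minmax}) and (\ref{onleaf}), $u_{R,r}(Y)=-ry+O(1)$. This gives the stated pole, and $u_{R,r}$ is $\omega$-psh across $R$.

It remains to compare $u_r$ with a competitor $v$. There is nothing to prove where $h\ge r$. Take $X$ with $h(X)=r$ and put $W(z)=(v-u_r)(F(X,z))$. The form $\Omega$ vanishes on the leaf, so by (\ref{onleaf})
\[
dd^cW=F(X,\cdot)^*(\omega+dd^cv)\ge0.
\]
Thus $W$ is subharmonic on $\HH$ or identically $-\infty$, and its upper limits on $\mathbb R$ are non positive. In case (b) $W$ is bounded above. In case (a) the inequalities (\ref{tan}) give, uniformly in $x$,
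\[
\frac{4r^2}{2ry+A}\le\Ext_\lambda(F(X,z))\le\frac{2r}{y}.
\]
Together with (\ref{growth}) and (\ref{ubd}) this shows that $W-\epsilon y$ is bounded above for each $\epsilon>0$. In either case the Phragm\'en-Lindel\"of principle gives $W\le0$. These curves cover $\{h<r\}$, apart from $R$ in case (b), and so $v\le u_r$.
\end{proof}

As $r\to\infty$ we have $u_{\lambda,r}/r^2\to-1/\Ext_\lambda$ and $u_{R,r}/r\to\log\tanh d_T(R,\cdot)$. The limits are the plurisubharmonic functions of Teichm\"uller geometry found by Miyachi \cite{Miy} and Krushkal \cite{Kru}.

A compactly supported potential with a pole gives a lower bound for volumes, as in the method of Hwang and To \cite{HT}.

\begin{corollary}\label{vol}
Let $V$ be an analytic subset of $\{E_R<A+4r\}$ of pure dimension $k$, with multiplicity $e$ at $R$. Then
\[
\int_V\omega^k\ge e\,(2\pi r)^k.
\]
For every $r$, equality holds for the discs $\{[\zeta\nu_\varphi]:|\zeta|<1\}$ with $h_R([\nu_\varphi])=r$.
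\end{corollary}
\begin{proof}
Let $r'<r$ and $u=u_{R,r'}$. The function $u$ has compact support in the domain and is locally bounded away from $R$. The positive measure $(\omega+dd^cu)^k\wedge[V]$ is therefore defined \cite[Chap.~III, Sec.~4]{Dem}. By Stokes' theorem its mass is $\int_V\omega^k$. By the comparison theorem for Lelong numbers \cite[Chap.~III, Sec.~7]{Dem} its mass at $R$ is at least $e(2\pi r')^k$. Now let $r'\to r$.

On one of the discs $\omega=-dd^c\Phi$ away from the center, and $\Phi$ is bounded. On the boundary circle $d\Phi=r\,dy$. Stokes' theorem gives area $2\pi r$.
\end{proof}

\section{The systole and modular forms}\label{systole}

We pass to the Deligne-Mumford orbifold $\Mbar$, where all short geodesics must be considered at once. Near a stable curve the boundary divisor $\delta$ is defined by the product of the plumbing parameters $t_j$. The following results are needed.

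The line bundle $\kappa$ of the first Mumford class has a continuous metric $\|\ \|$ with Chern current $\omega/\pi^2$ \cite{Wpos,Whyp}. As a node forms, its curve $\alpha_j$ satisfies
\begin{equation}\label{plumb}
\log(1/|t_j|)\sim2\pi^2/\ell_{\alpha_j}\sim2\pi/\Ext_{\alpha_j},
\end{equation}
locally uniformly on $\Mbar$ \cite{Whyp,Mas}. The class $\kappa-\tau\delta$ is ample for $0<\tau<1/11$ \cite{CH}. The space $\Mbar$ has a finite Galois cover that is a smooth projective variety \cite{Loo}.

A \emph{modular form of weight $k$} is a holomorphic section $\Theta$ of $\kappa^k$ over $\Mbar$. With our normalizations $\frac{\pi}{2k}\log\|\Theta\|$ is $\omega$-psh. For a positive rational $\tau$ define the extremal function $\Psi_\tau$ on $\caT$ as the upper semicontinuous regularization of
\[
\sup\Bigl\{\frac{\pi}{2k}\log\|\Theta\|\ :\ k\ge1,\ \ \|\Theta\|\le1\mbox{ on }\Mbar,\ \ \operatorname{ord}_\delta\Theta\ge k\tau\Bigr\},
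\]
with $\Theta$ of weight $k$. For a weighted multicurve $\lambda$ let $|\lambda|$ be the sum of its weights. For $L>0$ define
\[
U_L(Y)=\inf_\lambda\ \frac12\Bigl(\int_0^1\ell_\lambda(\gr_{t\lambda}^{-1}Y)\,dt-L|\lambda|\Bigr),
\]
the infimum taken over all weighted multicurves. This function is mapping class group invariant, and it is the infimum of $u_{\lambda,L/2}$ over the multicurves with $|\lambda|=1$. By Theorem \ref{env}, $U_L\le0$, with equality exactly where the systole is at least $L$.

\begin{lemma}\label{Upsh}
For $L<2\arsinh1$ the function $U_L$ is continuous and $\omega$-psh.
\end{lemma}
\begin{proof}
Fix $Y_0$ and let $\Sigma$ be its set of simple closed geodesics of length less than $2\arsinh1$. These are disjoint by the collar theorem \cite[Chap.~4]{Bus}. On a small ball about $Y_0$, every simple closed geodesic of length at most $L$ belongs to $\Sigma$.

Take $Y$ in the ball and any disjoint curves $\alpha_1,\dots,\alpha_m$. For $\lambda=\sum y_j\alpha_j$ the quantity in the definition of $U_L$ is $\Phi(Y,y)-\frac L2\sum y_j$, with $\Phi$ the potential (\ref{pot}). By (\ref{asym}) and (\ref{comp}), $\Phi(Y,y)\ge\frac14\sum y_j^2\Ext_{\alpha_j}(Y)$. So there is a minimum on the closed orthant, in a range of $y$ that is locally bounded in $Y$. At the minimum write $Y=\gr_\lambda X$. If $y_j>0$ then $\ell_{\alpha_j}(X)=L$ by (\ref{hess}). Hence $\ell_{\alpha_j}(Y)\le L$ by (\ref{comp}), and $\alpha_j\in\Sigma$.

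On the ball $U_L$ is therefore the infimum over the single orthant of weights on $\Sigma$. It is continuous, and it is $\omega$-psh by Lemma \ref{cont} and the minimum principle.
\end{proof}

\begin{theorem}\label{modular}
Let $\tau$ be a positive rational and $L=2\pi\sqrt\tau$. Then $\Psi_\tau\le U_L$. If $L<2\arsinh1$ then
\[
\Psi_\tau=U_L,
\]
and in particular $\Psi_\tau(Y)=0$ if and only if $\sys(Y)\ge L$.
\end{theorem}
\begin{proof}
Put $r=L/2$, so that $r^2=\pi^2\tau$. Let $v=\frac{\pi}{2k}\log\|\Theta\|$ be a function in the definition of $\Psi_\tau$, and let $\lambda=\sum a_j\alpha_j$ with $a_j>0$ and $\sum a_j=1$. Consider a sequence in $\caT$ with $\Ext_\lambda\to0$. After passing to a subsequence the images converge in $\Mbar$, and by (\ref{comp}) each $\alpha_j$ becomes a node. The order of vanishing and (\ref{plumb}) give
\[
v\le\frac{\pi\tau}{2}\sum_j\log|t_j|+O(1)=-(r^2+o(1))\sum_j\frac1{\Ext_{\alpha_j}}.
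\]
By (\ref{comp}) and the Cauchy-Schwarz inequality,
\[
\Ext_\lambda\sum_j\frac1{\Ext_{\alpha_j}}\ge\Bigl(\sum_ja_j\Bigr)^2=1.
\]
So $v$ satisfies (\ref{growth}), and $v\le u_{\lambda,r}$ by Theorem \ref{env}. The function $u_{\lambda,r}$ is continuous, so $\Psi_\tau\le u_{\lambda,r}$. Taking the infimum over $\lambda$ gives $\Psi_\tau\le U_L$.

Now suppose $L<2\arsinh1$. Then $\tau<0.079<1/11$. We work on a smooth projective Galois cover of $\Mbar$. By Lemma \ref{Upsh} the function $U_L$ is $\omega$-psh off the boundary. It is bounded above and $\omega$ has continuous potentials, so it extends as an $\omega$-psh function. Near a general boundary point, with pinching curve $\alpha$, (\ref{ubd}) and (\ref{plumb}) give
\[
U_L\le u_{\alpha,r}=\Bigl(\frac{\pi\tau}2+o(1)\Bigr)\log|t|.
\]
The metric $\|\ \|e^{-2U_L/\pi}$ on $\kappa$ thus has a positive Chern current whose generic Lelong numbers along the boundary are at least those of $\tau\delta$. By Siu's theorem it defines a positively curved singular metric on the ample class $\kappa-\tau\delta$.

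By Demailly's approximation theorem \cite{Dreg}, \cite[Appendix]{GZ}, the weight of such a metric is an $L^1$ limit of weights $\frac1{2k}\log\sum_i|S_{k,i}|^2$. Here the $S_{k,i}$ are sections of the $k$-th power. Replacing the family by one Gaussian linear combination changes the weight by $O(1/k)$ in expected $L^1$ norm, so a single section suffices for each $k$. Multiply it by the canonical section of $k\tau\delta$ and take the product of the translates under the covering group. After raising to a fixed power, the product descends to $\Mbar$. We obtain modular forms $\Theta_n$ of weights $k_n$, with $\operatorname{ord}_\delta\Theta_n\ge k_n\tau$, such that
\[
v_n=\frac{\pi}{2k_n}\log\|\Theta_n\|\longrightarrow U_L\quad\mbox{in }L^1.
\]
Hartogs' lemma gives $\limsup_n\sup v_n\le0$. By definition $\Psi_\tau\ge v_n-\sup v_n$, and so $\Psi_\tau\ge U_L$ almost everywhere. Since $\Psi_\tau$ is upper semicontinuous and $U_L$ is continuous, the inequality holds everywhere.
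\end{proof}

For larger $L$, geodesics shorter than $L$ can cross and we have only the inequality $\Psi_\tau\le U_L$.

\end{document}
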